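\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\epsilon}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Bochner--Riesz estimates for arbitrary surfaces]{Bochner--Riesz estimates for arbitrary surfaces in three dimensions and Maxwell's equations in anisotropic media}
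\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Bochner--Riesz conjecture for every smooth surface in $\R^3$, with no assumption on the signs or the vanishing of the principal curvatures. For negative index we determine the $L^p$--$L^q$ range up to one boundary segment. It depends on the number of non-vanishing principal curvatures, but not on their signs. Singular algebraic surfaces are covered as well, which gives resolvent bounds and Riesz summability for Maxwell's equations in all homogeneous anisotropic media. These results follow from an $L^3$ square function estimate for sublevel sets of polynomials. We deduce it from the Bochner--Riesz theorem for the sphere due to OpenAI and the Kakeya theorem of Wang and Zahl.
\end{abstract}

\maketitle

\section{Introduction}

In this article we determine the $L^p$-mapping properties of Fourier multipliers which are singular along an arbitrary surface in $\R^3$. Let $\psi\in C^\infty(\R^2)$ be real-valued, let $\chi\in C_c^\infty(\R^3)$, and write $\xi=(\xi',\xi_3)$. The \emph{Bochner--Riesz operator} of index $\lambda>-1$ for the graph of $\psi$ is
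\begin{equation}\label{eq:BR}
(S^\lambda f)\,\widehat{}\,(\xi)=\chi(\xi)\,(\xi_3-\psi(\xi'))_+^{\lambda}\,\hat f(\xi).
\end{equation}
Our first result needs no hypothesis on the curvature.

\begin{theorem}\label{thm:BR}
Let $1\le p\le\infty$. For every $\psi$ and $\chi$, the operator $S^\lambda$ is bounded on $L^p(\R^3)$ if
\[
\lambda>\max\Big\{3\Big|\frac1p-\frac12\Big|-\frac12,\,0\Big\}.
\]
\end{theorem}

By a partition of unity, the Riesz means of every positive homogeneous elliptic operator with constant coefficients on $\R^3$ are bounded in this range. The range is optimal as soon as the Gaussian curvature is non-zero at one point of the surface where $\chi\neq0$.

In the plane, the circle was treated by Carleson--Sj\"olin \cite{CS} and arbitrary smooth curves by Sj\"olin \cite{Sjolin}. The sphere in $\R^3$ was settled recently by OpenAI \cite{OpenAI}, to whose introduction we refer for the history. Much less was known for non-elliptic surfaces. If the Gaussian curvature does not vanish, Fefferman's argument \cite{Fefferman} gives the range $\max(p,p')\ge4$. For the related restriction problem on negatively curved surfaces, Demeter--Wu \cite{DW} and Guo--Liu--Xi \cite{GLX} reached the exponent $22/7$; see also Craig--Stovall \cite{CrS}. To our knowledge, Theorem \ref{thm:BR} was not known for any surface with a point of negative curvature.

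We turn to negative index $\lambda=-\alpha$; see \cite{Borjeson,CKLS,KL} for elliptic surfaces. In their work on time-harmonic Maxwell's equations, Mandel--Schippa \cite[Theorem~1.3]{MS} considered surfaces with $k$ non-vanishing principal curvatures and found the sharp range for $\alpha\ge\frac12$. They left the case $\alpha<\frac12$ open. In \cite[Section~4.3]{MS} they expressed the expectation that the optimal range then depends on the signature of the surface, as it does for general oscillatory integral operators \cite{BG,HI,BHR}. In three dimensions it does not, except possibly on one boundary segment.

\begin{theorem}\label{thm:neg}
Let $k\in\{0,1,2\}$ and $0<\alpha<\frac12$. Suppose that at least $k$ principal curvatures of the graph of $\psi$ are non-zero at each point of $\supp\chi$. Then $S^{-\alpha}:L^p(\R^3)\to L^q(\R^3)$ is bounded if
\begin{equation}\label{eq:range}
\frac1p>\frac{1+\alpha}3,\qquad \frac1q<\frac{2-\alpha}3,\qquad \frac1p-\frac1q>\frac{2\alpha}{k+2}.
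\end{equation}
Boundedness for all such surfaces requires the first two conditions, and the third one with $\ge$.
\end{theorem}

In \cite{MS} the right-hand side of the third condition is larger by $\frac{(4-k)(1-2\alpha)}{6(k+2)}$. We do not decide the case of equality in this condition.

The characteristic surfaces of systems need not be smooth. Fresnel's surface of a biaxial crystal has regions of positive and of negative curvature, circles of parabolic points, and four conical singularities \cite[Section~3]{MS}. The next theorem allows for arbitrary algebraic singularities.

\begin{theorem}\label{thm:rat}
Let $\chi\in C_c^\infty([-1,1]^3)$, and let $F,G$ be complex polynomials of degree at most $d$ with $|F|\le|G|$ and $0<\delta\le|G|\le1$ on $[-2,2]^3$. For $\frac32\le p\le3$ and $\e>0$,
\[
\|(\chi F/G)(D)f\|_{L^p(\R^3)}\les_{d,\chi,\e}\delta^{-\e}\|f\|_{L^p(\R^3)}.
\]
\end{theorem}

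Let the permittivity $\boldsymbol\varepsilon$ and the permeability $\boldsymbol\mu$ be constant positive-definite matrices, which need not commute. Time-harmonic Maxwell's equations with frequency $\omega$ are the resolvent equation of
\[
\bM(E,H)=(-i\boldsymbol\varepsilon^{-1}\nabla\times H,\ i\boldsymbol\mu^{-1}\nabla\times E).
\]

\begin{corollary}\label{cor:Max}
Let $\frac32\le p\le3$ and $\e>0$. For all $\omega\in\C\setminus\R$,
\[
\|(\bM-\omega)^{-1}\|_{L^p\to L^p}\les\frac1{|\im\omega|}\Big(\frac{|\omega|}{|\im\omega|}\Big)^{\e}.
\]
For every $\lambda>0$, the Riesz means $(1-\bM^2/r^2)_+^\lambda$ are bounded on $L^p(\R^3;\C^6)$, uniformly in $r>0$.
\end{corollary}

The first factor is the size of the resolvent on $L^2$, so the bound is sharp up to $\e$.

All of these results come from one square function estimate. A \emph{bump adapted to} a box $\Theta$ is a smooth function supported in $\Theta$ whose derivatives of each order are $O(1)$ once $\Theta$ is mapped affinely onto $[-1,1]^3$. A \emph{system of overlap $n$} is a family of bumps such that no point lies in more than $n$ of the supports.

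\begin{theorem}\label{thm:sq}
Let $P$ be a real polynomial of degree at most $d$ with $|P|\le1$ on $[-1,1]^3$, let $0<\delta<\frac12$, and let $\e>0$. There is a system $(m_k)$ of overlap $O(\delta^{-\e})$, adapted to boxes on which $|P|\les\delta$, such that
\[
\|f\|_{L^3(\R^3)}\les\delta^{-\e}\Big\|\Big(\sum_k|m_k(D)f|^2\Big)^{1/2}\Big\|_{L^3(\R^3)}
\]
whenever $\supp\hat f\subset[-1,1]^3\cap\{|P|\le\delta\}$. There are at most $\delta^{-O(1)}$ boxes, and their sides lie between $\delta^{O(1)}$ and $O(1)$. All constants depend only on $d$ and $\e$.
\end{theorem}

Decoupling inequalities for arbitrary smooth surfaces in $\R^3$ are due to Li--Yang \cite{LY} and Guth--Maldague--Oh \cite{GMO}. We follow these works in treating all polynomials of a given degree at once, and the use of overlapping flat boxes comes from \cite{GMO}. Decoupling does not suffice for Theorem \ref{thm:BR}, which needs the sum inside the norm. The sharp square function estimate for the cone in $\R^3$ is due to Guth--Wang--Zhang \cite{GWZhang}. Temur \cite{Temur1,Temur2} obtained square function estimates for cones in higher dimensions and for elliptic quadrics, building on work of OpenAI.

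We use two recent theorems, and only through the following statements.

\begin{known}[{OpenAI \cite[Theorem~1.1]{OpenAI}}]\label{thm:A}
For every $\lambda>0$, the function $(1-|\xi|^2)_+^\lambda$ is a Fourier multiplier of $L^3(\R^3)$.
\end{known}

For a finite family $\mathcal P$ of convex bodies, let $\Delta(\mathcal P)$ be the supremum of $|U|^{-1}\sum_{P\in\mathcal P,\,P\subset U}|P|$ over all convex sets $U$.

\begin{known}[{Wang--Zahl \cite{WZ}, see \cite[Theorem~1.1]{GWZahl}}]\label{thm:B}
For every $\beta>0$ there is $\eta>0$ such that, for small $a$, every family $\mathcal T$ of tubes in $\R^3$ of radius $a$ and length $1$ with $\Delta(\mathcal T)\le a^{-\eta}$ satisfies $|\bigcup_{T\in\mathcal T}T|\ge a^\beta\sum_{T\in\mathcal T}|T|$.
\end{known}

Theorem \ref{thm:A} is taken from a preprint. Independently of it, our argument shows that the Bochner--Riesz conjecture for the sphere implies all the results above.

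We sketch the proof of Theorem \ref{thm:sq}. It is an iteration. At an intermediate stage we face a square function whose pieces have Fourier supports in boxes of unrelated shapes, so no change of variables normalizes all of them. Theorem \ref{thm:B} arranges the dual boxes into essentially disjoint convex sets, and there are three cases.
\begin{itemize}
\item The dual boxes can be thickened in two directions at little cost. Then orthogonality cuts the Fourier supports into thin pieces.
\item The convex sets are much wider than the dual boxes in one direction. Then orthogonality cuts the surface into plane curves. A plane curve has no signature: it is locally close to a circle, which lies on a sphere, and Theorem \ref{thm:A} applies.
\item The convex sets are not much larger than the dual boxes. Then different shapes hardly interact. Each shape can be normalized separately and treated by the broad--narrow method of Bourgain--Guth \cite{BG}.
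\end{itemize}
The argument is confined to $\R^3$, because Theorem \ref{thm:B} fails in higher dimensions.

\medskip

\emph{Outline of the paper.} In Section \ref{sec:red} we state two propositions and derive the theorems from them. Section \ref{sec:geo} contains the geometry of boxes and the proof of the second proposition. Plane curves are treated in Section \ref{sec:curves} and boxes of one shape in Section \ref{sec:one}. In Section \ref{sec:all} we combine these estimates to prove the first proposition.

\section{Reduction to thin decompositions}\label{sec:red}

\subsection{Notation and orthogonality}
Throughout, $R$ is a large parameter. Implicit constants may depend on the degree $d\geq 1$ and on fixed parameters $\e,\gamma,N$, where $0<\e<\frac1{100}$. \emph{The letter $C$ in an exponent denotes a number depending only on $d$.} We write $X\lea Y$ if $X\le C_\kappa R^\kappa Y$ for every $\kappa>0$.

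All convex bodies below have inradius and diameter between $R^{-O(1)}$ and $R^{O(1)}$, and all systems have at most $R^{O(1)}$ members. By John's theorem we do not distinguish a convex body from a comparable box. A polynomial which is $O(s)$ on a box is $O(s)$ on its bounded dilates, and so are its derivatives once the box is normalized. A product of bumps adapted to translates of symmetric boxes $\Theta,\Theta'$ is adapted to a translate of a bounded dilate of $\Theta\cap\Theta'$.

All functions are Schwartz functions with compact Fourier support. For a countable family $u=(u_j)$ put
\[
\nn u=\Big\|\Big(\sum_j|u_j|^2\Big)^{1/2}\Big\|_{L^3(\R^3)}.
\]
For families $v_i$ we have
\begin{equation}\label{eq:super}
\sum_i\nn{v_i}^3\le\nn{(v_i)_i}^3.
\end{equation}
If a system $(m_{j,k})_k$ is given for each $j$, we write $\bA u=(m_{j,k}(D)u_j)_{j,k}$ and call $\bA$ a system as well.

For a symmetric convex body $B$ with polar body $B^*$ and norm $|\cdot|_B$, let $\varphi_B=|B|^{-1}(1+|x|_B)^{-10}$. Let $\Pi_{B^*}$ be a partition of unity formed by lattice translates of a bump adapted to $B^*$; we keep only the members which meet a large ball containing the Fourier supports in question. For balls of radius $r$ we write $\varphi_r$ and $\Pi_r$. We use three standard facts:
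\begin{align}
|u|^2&\les|u|^2*\varphi_B&&\text{if $\supp\hat u$ lies in a translate of $O(1)B^*$},\label{eq:lc}\\
\Big|\sum_ku_k\Big|^2*\varphi_B&\les\sum_k|u_k|^2*\varphi_B&&\text{if the sets $\supp\hat u_k+B^*$ overlap boundedly},\label{eq:lo}\\
\sum_{\pi\in\Pi_{B^*}}|\pi(D)u|^2&\les|u|^2*\varphi_B.\label{eq:lb}
\end{align}
In \eqref{eq:lc} the exponent $10$ may be replaced by any larger one.

Let $\cM w=\sup_B|w|*\varphi_B$, the supremum being taken over all bodies of the size described above.

\begin{lemma}\label{lem:max}
We have $\|\cM w\|_3\lea\|w\|_3$.
\end{lemma}

\begin{proof}
By \cite{Bourgain,Tao}, Theorem \ref{thm:A} implies the Nikodym maximal estimate in $\R^3$: the maximal average over $a\times a\times1$ tubes through a point has norm $O_\kappa(a^{-\kappa})$ on $L^3$. The average over a box is dominated by the composition of three averages over thin tubes parallel to its axes. There are $O(\log R)$ dyadic lengths for these tubes. The tails of $\varphi_B$ are summed by scaling.
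\end{proof}

The first part of the next lemma is a version of C\'ordoba's square function estimate \cite{Cordoba}.

\begin{lemma}\label{lem:orth}
\textup{(i)} A system $\bA$ of overlap $n$ satisfies $\nn{\bA u}\lea n^{1/2}\nn u$.

\textup{(ii)} For each $j$ let $Y_j\subset Y$ be a union of translates of a symmetric body $B_j$. Then
\[
\sum_j\int_{Y_j}|u_j|^2\lea|Y|^{1/3}\,\nn{(\Pi_{B_j^*}u_j)_j}^2.
\]
\end{lemma}

\begin{proof}
(i) Let $0\le w\in L^3$, fix $f=u_j$, let $m_k$ be adapted to a translate of $B_k^*$, and put $w_k=w*\varphi_{B_k}$. By \eqref{eq:lc}, $\int|m_k(D)f|^2w\les\int|m_k(D)f|^2w_k$. For dyadic $s$ let $\Omega_s=\{\cM w\ge R^{-\kappa}s\}$. If $w_k(x)\sim s$, then $x+R^{\kappa/20}B_k\subset\Omega_s$. At such $x$ the kernel decay gives
\[
|m_k(D)(1_{\Omega_s^c}f)|^2\les_A R^{-A}|f|^2*\varphi_{B_k}\quad\text{for every }A.
\]
Applying Plancherel's theorem to $1_{\Omega_s}f$, we obtain
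\[
\sum_k\int|m_k(D)f|^2w_k\les n\sum_ss\int_{\Omega_s}|f|^2+\int|f|^2\cM w\les nR^\kappa\int|f|^2\cM w.
\]
Sum over $j$, and use H\"older's inequality, Lemma \ref{lem:max} and duality.

(ii) We have $1_{Y_j}\les1_{Y_j}*\varphi_{B_j}\le\cM1_Y$. By \eqref{eq:lo}, the left-hand side is at most a constant times $\int\sum_j\sum_{\pi\in\Pi_{B_j^*}}|\pi(D)u_j|^2\,\cM1_Y$. We conclude as before.
\end{proof}

\subsection{Thin decompositions}
Given a tiling of $\R^3$ by translates $Q$ of a symmetric box $B$, let $\phi_Q$ be translates of a Schwartz function at scale $B$ such that $|\phi_Q|\ge1$ on $2Q$ and $\supp\hat\phi_Q\subset B^*$. We call $f\mapsto(\phi_Qf)_Q$ a \emph{localization}. Note that $\sum_Q|\phi_Q|^2\les1$, and that $\nn u^3\sim\sum_Q\nn{\phi_Qu}^3$ if the same tiling is used for all $j$.

A \emph{decomposition} $\bA$ is a composition of boundedly many localizations and systems of bounded overlap. At each stage the operation may depend on the member of the family to which it is applied, and members may be discarded. By Lemma \ref{lem:orth}(i),
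\begin{equation}\label{eq:bdd}
\nn{\bA u}\lea\nn u,
\end{equation}
and this remains true if each $u_j$ is itself a family.

We consider families $u$ which come with boxes $\Theta_j$ and real polynomials $P_j$ of degree at most $d$ such that
\begin{equation}\tag{$H_\delta$}
|P_j|\les1\text{ on }\Theta_j,\qquad\supp\hat u_j\subset\{\xi\in O(1)\Theta_j:\ |P_j(\xi)|\les\delta\}.
\end{equation}
The word \emph{normalized} refers to affine coordinates in which $\Theta_j=[-1,1]^3$. A subset of $O(1)\Theta_j$ is \emph{$K$-thin} if it lies within normalized distance $O(1/K)$ of a line, or in a convex set on which $|P_j|\les1/K$. This property survives enlarging the set by normalized distance $O(1/K)$. A decomposition is \emph{$K$-thin} if each of its components depends only on the restriction of the corresponding $\hat u_j$ to a $K$-thin set.

The following proposition is the core of the paper. It is proved in Section \ref{sec:all}.

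\begin{proposition}\label{prop:main}
Given $d,\e,\gamma,N$, there is $\eta>0$ with the following property. Let $u$ have at most $R^N$ members and satisfy $(H_\delta)$ with $\delta=R^{-\gamma}$, where the sides of the $\Theta_j$ lie in $[R^{-N},R^N]$. Then there are a dyadic $K\in[R^\eta,\delta^{-1}]$ and a $K$-thin decomposition $\bA$ such that
\[
\nn u\lea K^\e\,\nn{\bA u}.
\]
\end{proposition}

The thin sets in this proposition depend on the position in physical space. The second proposition, proved in Section \ref{sec:geo}, replaces them by a fixed family of boxes.

\begin{proposition}\label{prop:boxes}
Let $P,\tilde P$ be real polynomials of degree at most $d$ which are $O(1)$ on $[-1,1]^3$. Let $t\le R^{-\gamma}$ and $t^{-20}\le K\le R$. Let $q$ be a cube of side $O(t^2)$ containing a point of $[-1,1]^3$ at which $|\nabla\tilde P|\ge t$. There is a system of overlap $O(K^\e)$, adapted to boxes with sides in $[K^{-1},1]$ on which $|P|\les K^{-1/3}$, with the following property. If $\sigma$ is $K$-thin for $P^2+\tilde P^2$, then
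\[
\sigma\cap q\cap\{P^2+\tilde P^2\le1/K\}
\]
is covered by at most $d$ sets $\{m=1\}$ with $m$ in the system.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:sq}}
Put $R=1/\delta$ and $N=20$. We may assume that $R$ is large.

\emph{One step.} Consider a family of at most $R^N$ functions, with boxes $\Theta_j$ as in Proposition \ref{prop:main}, such that
\[
\sup_{\Theta_j}|P_j|=1,\qquad\supp\hat u_j\subset\Theta_j\cap\{|P_j|\le R^{-\e}\}.
\]
We claim that, for some $\eta=\eta(d,\e)>0$,
\begin{equation}\label{eq:step}
\nn u\lea\sum_{K\text{ dyadic},\ R^\eta\le K\le R^\e}K^{C\e}\,\nn{\bB_Ku}.
\end{equation}
Here $\bB_K$ is a system of overlap $O(K^\e)$ whose $j$-th part depends only on $\Theta_j$ and $P_j$. Each of its bumps is supported in a box with normalized sides in $[K^{-1},1]$ on which $|P_j|\les K^{-1/3}$.

We work in normalized coordinates and suppress $j$. Let $t_0=R^{-\e}$. Given $t_{k-1}$, let $\eta_k$ be the exponent from Proposition \ref{prop:main} for degree $2d$, with $t_{k-1}$ in place of $\delta$ and $N+1$ in place of $N$. Put $t_k=R^{-\e\eta_k}$. Then $t_0\le t_1\le\dots\le t_d\ll1$.

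Write $|\nabla^kP|=\max_{|\nu|=k}|\partial^\nu P|$. For $1\le k\le d$ let $\chi_k$ be the sum of those $\pi\in\Pi_{t_k^2}$ whose support meets $\Theta\cap\{|\nabla^kP|\ge t_k\}$. Put
\[
u^{(k)}=\prod_{l<k}(1-\chi_l(D))u=u-\sum_{l<k}\chi_l(D)u^{(l)}.
\]
On the Fourier support of $u^{(k)}$ we have $|\nabla^lP|\le t_l$ for all $l<k$. Since $\sup_\Theta|P|=1$, Taylor's formula shows that $u^{(d+1)}=0$. Hence $\nn u\le\sum_ka_k$ with $a_k=\nn{\chi_k(D)u^{(k)}}$.

Fix $k$, and let $v$ be the family of all $\pi(D)u_j^{(k)}$ with $\pi$ occurring in $\chi_k$. Then $a_k\les t_k^{-3}\nn v$. For each $\pi$ choose a derivative $\tilde P$ of $P$ of order $k-1$ with $|\nabla\tilde P|\ge t_k$ at a point of $\Theta\cap\supp\pi$. We have $P^2+\tilde P^2\le t_{k-1}$ on the Fourier support of $\pi(D)u^{(k)}$. Proposition \ref{prop:main} yields $K=K_k\in[t_k^{-1/\e},t_{k-1}^{-1}]$ and a decomposition $\bA$, which is $K$-thin for the polynomials $P^2+\tilde P^2$, with
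\[
a_k\lea K^{4\e}\nn{\bA v}.
\]

Let $\bB$ consist of the systems from Proposition \ref{prop:boxes} for the cubes $q=\supp\pi$. Let $A$ be a component of $\bA$, acting on the member $g$ of $v$. There are bumps $m_1,\dots,m_s$ of $\bB$, $s\le d$, such that $A\prod_i(1-m_i(D))g=0$. Expanding the product expresses $Ag$ as a sum of fewer than $2^d$ terms $\pm Am_{i_1}(D)\cdots m_{i_r}(D)g$ with $r\ge1$. By \eqref{eq:bdd} and Lemma \ref{lem:orth}(i),
\[
\nn{\bA v}\les\sum_{r=1}^d\nn{\bA\bB^rv}\lea K^{C\e}\nn{\bB v}.
\]
Let $\bB_{k,K}$ be the system of the products $m\pi$, so that $\bB v=\bB_{k,K}u^{(k)}$. The second formula for $u^{(k)}$ and Lemma \ref{lem:orth}(i) give
\[
a_k\lea K_k^{C\e}\Big(\nn{\bB_{k,K_k}u}+\sum_{l<k}a_l\Big).
\]
For $l<k$ we have $K_k\le t_l^{-1}\le K_l$. Induction on $k$ now proves \eqref{eq:step} with $\bB_K=\bigcup_k\bB_{k,K}$.

\emph{Iteration.} Start with $f$ and the box $[-1,1]^3$. Call a piece \emph{finished} if $|P|\le R^\e\delta$ on its box. Apply \eqref{eq:step} to the family of unfinished pieces, with $P_j=P/\sup_{\Theta_j}|P|$, and repeat this for each term on the right. After steps with parameters $K^{(1)},\dots,K^{(n)}$ we have $|P|\les(K^{(1)}\cdots K^{(n)})^{-1/3}$ on all boxes. So the process ends after $O(1/\eta)$ steps, and $K^{(1)}\cdots K^{(n)}\le R^4$ throughout. In particular, the number of pieces and the sides of the boxes obey the bounds with $N=20$.

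The finished pieces are $m(D)f$, where the products of bumps $m$ do not depend on $f$ and form a system of overlap $O(R^{C\e})$. The total loss is $O(R^{C\e})$. Finally, divide the box to which $m$ is adapted into $O(R^{3\e})$ congruent boxes by a partition of unity, and keep those which meet $\{|P|\le\delta\}$. On them $|P|\les\delta$, and the subdivision costs $R^{C\e}$. Since $\e$ is arbitrary, the proof is complete. \qed

\subsection{Proofs of the multiplier estimates}
Let $m$ be a multiplier supported in $[-1,1]^3\cap\{|P|\le\delta\}$. If the products $m_km$ with the bumps from Theorem \ref{thm:sq} are again bumps, then that theorem and Lemma \ref{lem:orth}(i) give
\begin{equation}\label{eq:mult}
\|m(D)f\|_3\les_\e\delta^{-\e}\|f\|_3.
\end{equation}

\begin{proof}[Proof of Theorems \ref{thm:BR} and \ref{thm:neg}]
We have $S^\lambda=\sum_\delta\delta^\lambda T_\delta$, where $\delta\les1$ is dyadic and $T_\delta$ has the multiplier $\chi(\xi)\zeta((\xi_3-\psi(\xi'))/\delta)$ with $\zeta\in C_c^\infty(\R)$. Localize it to one of $O(\delta^{-3\e})$ cubes of side $\delta^\e$. Let $\psi_0$ be the Taylor polynomial of $\psi$ of degree $\lceil1/\e\rceil$ at the centre, and put $P=\xi_3-\psi_0$. The function $(\psi-\psi_0)/\delta$ has bounded derivatives relative to the cube, and $P/\delta$ has bounded derivatives relative to every box on which $|P|\les\delta$. So \eqref{eq:mult} applies, and we obtain
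\begin{equation}\label{eq:Tdelta}
\|T_\delta\|_{L^3\to L^3}\les_\e\delta^{-\e}\quad\text{for every }\e>0.
\end{equation}
The inequality $\|\check m\|_1\les\|m\|_2^{1/4}\|\nabla^2m\|_2^{3/4}$ gives $\|T_\delta\|_{L^\infty\to L^\infty}\les\delta^{-1}$. Interpolation, duality and summation in $\delta$ prove Theorem \ref{thm:BR}.

Under the hypothesis of Theorem \ref{thm:neg} we have $\|T_\delta\|_{L^2\to L^q}\les\delta^{1/2}$ for $\frac1q=\frac k{2(k+2)}$. See \cite[Lemma~4.3]{MS} for $k\ge1$; for $k=0$ this is the Cauchy--Schwarz inequality. Interpolation with \eqref{eq:Tdelta} gives, for $0<\alpha'<\frac12$,
\[
\|T_\delta\|_{L^p\to L^q}\les\delta^{\alpha'-\e}\quad\text{if}\quad\frac1p=\frac{1+\alpha'}3,\quad\frac1p-\frac1q=\frac{2\alpha'}{k+2}.
\]
The bound persists under duality and interpolation. Since $\chi$ has compact support, it also persists when $p$ is decreased or $q$ is increased. Taking $\alpha'>\alpha$ close to $\alpha$ and summing in $\delta$ proves boundedness in the range \eqref{eq:range}.

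The necessary conditions are the classical ones; cf.\ \cite{Borjeson}. Near a point of non-zero Gaussian curvature, of either sign, stationary phase shows that the kernel of $S^{-\alpha}$ has size $|x|^{\alpha-2}$ on an open cone. It must belong to $L^q\cap L^{p'}$, which gives the first two conditions. For $\psi=\pm\xi_1^2\pm\dots\pm\xi_k^2$, test $S^{-\alpha}$ on a bump adapted to a box at distance $\sim\delta$ from the surface, with one side $\sim\delta$, $k$ sides $\sim\delta^{1/2}$ and $2-k$ sides $\sim1$. This gives $\frac{k+2}2(\frac1p-\frac1q)\ge\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rat}]
Let $P=|G|^2$. With a suitable $\zeta\in C_c^\infty((\frac12,2))$,
\[
\chi F/G=\sum_s\chi\,\frac{F\overline G}s\,\zeta\Big(\frac Ps\Big),\qquad s\text{ dyadic},\quad\delta^2\les s\les1.
\]
Let $\Theta$ be a box of diameter $O(1)$ which meets $[-1,1]^3$ and on which $P\les s$. A fixed contraction of $\Theta$ lies in $[-2,2]^3$, where $|F\overline G|\le P$. So the polynomials $F\overline G/s$ and $P/s$ are $O(1)$ on $\Theta$. By \eqref{eq:mult}, the term with index $s$ has norm $O(s^{-\e})$ on $L^3$. Sum over $s$, and use duality and interpolation.
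\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Max}]
By scaling, let $|\omega|=1$. After conjugation with a constant matrix, the symbol $M(\xi)$ of $\bM$ is Hermitian, linear in $\xi$, and of rank $4$ for $\xi\ne0$. The projection $\pi_0(\xi)$ onto its kernel is smooth and homogeneous of degree zero. For large $|\xi|$,
\[
(M-\omega)^{-1}=-\omega^{-1}\pi_0+(M+|\xi|\pi_0-\omega)^{-1}(1-\pi_0)
\]
satisfies Mikhlin's condition uniformly in $\omega$. For bounded $\xi$, the entries of $|\im\omega|(M-\omega)^{-1}$ are bounded rational functions with denominator $G=\det(M-\omega)$, and $|\im\omega|^6\le|G|\les1$. Theorem \ref{thm:rat} gives the resolvent bound.

Let $g$ be a bump adapted to an interval of length $s$ in $[-2,2]$. It has an extension $\tilde g$ to a square of side $O(s)$ in $\C$ with $|\bar\partial\tilde g(\omega)|\les s^{-2}|\im\omega|$. The Helffer--Sj\"ostrand formula gives $\|g(\bM)\|_{L^p\to L^p}\les s^{-\e}$. A dyadic decomposition of $(1-x^2)^\lambda_+$ and scaling finish the proof.
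\end{proof}

\section{Properties of families of boxes}\label{sec:geo}

\subsection{Flat rectangles}
Let $\psi,g$ be polynomials on $\R^2$ with degrees and coefficients $O(1)$. For a convex set $\sigma$ put
\[
\fl(\sigma)=\inf_{l\text{ affine}}\ \sup_\sigma\,(|\psi-l|+|g|).
\]
A bounded dilation of $\sigma$ increases $\fl(\sigma)$ by a bounded factor. By restricting to segments we see that, at the cost of a bounded factor, $l$ may be taken to be the first order Taylor polynomial $l_x$ of $\psi$ at any $x\in\sigma$.

\begin{lemma}\label{lem:rect}
For large $K$ there is a family of rectangles $\omega$, with sides between $1/K$ and $O(1)$ and with $\fl(\omega)\les1/K$, such that the rectangles $2\omega$ overlap $O(K^\e)$ times and every convex $\sigma\subset[-1,1]^2$ with $\fl(\sigma)\le1/K$ lies in some $\omega$.
\end{lemma}

\begin{proof}
Let $A$ be a large constant. Each such $\sigma$ lies in a rectangle with sides in $[1/K,10]$ and $\fl\le A/K$. Multiply its width by $K^{\e/2}$ repeatedly, as long as the width does not exceed the length and $\fl\le A^{i+1}/K$ after the $i$-th multiplication. This stops after $i\les1/\e$ multiplications. Call the result \emph{terminal of level $i$}.

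Fix $i$ and the dyadic sizes $\ell\ge w$ of the sides. Call two rectangles close if each lies in the $10$-fold dilate of the other. Choose a maximal set of terminal rectangles with these parameters of which no two are close. The $10$-fold dilates of the chosen rectangles have the covering property. Since there are $O(\log^2K)$ choices of parameters, it remains to show that a point $x$ lies in $20\omega$ for $O(K^{\e/2})$ chosen $\omega$.

Put $\theta=K^{\e/2}w/\ell$. An arc of length $w/\ell$ contains the long directions of $O(1)$ such $\omega$, so we may assume $\theta\ll1$. These directions belong to
\[
X=\{e\in\mathbb S^1:\ (|\psi-l_x|+|g|)(x+se)\le A_0A^{i+1}/K\text{ for }|s|\le\ell\},
\]
where $A_0$ is independent of $A$. The set $X$ is semialgebraic of bounded complexity, so it consists of $O(1)$ arcs and points. Suppose that the direction of $\omega$ lies in an arc of $X$ of length $\theta$. The sector with vertex $x$ and radius $\ell$ over this arc has $\fl\le A_0A^{i+1}/K$, and a bounded dilate of it contains the rectangle $\omega$ widened by $K^{\e/2}$. For large $A$ this contradicts the stopping rule. So the directions lie in $O(1)$ arcs of length at most $\theta$, and the claim follows.
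\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:boxes}]
We may assume that $q$ contains a point $\xi_0$ with $P^2+\tilde P^2\le1/K$. After permuting the coordinates, $|\partial_3\tilde P|\sim|\nabla\tilde P|\gtrsim t$ on a ball of radius $\sim t$ about $\xi_0$. By the analytic implicit function theorem, rescaled by $t$, the level set of $\tilde P$ through $\xi_0$ is a graph $\xi_3=h(\xi')$ there, with $|\partial^\nu h|\les_\nu t^{1-|\nu|}$ for $\nu\ne0$. Over $q$, the Taylor polynomial $\psi$ of $h$ of degree $n$ differs from $h$ by $O(t^n)$. We fix $n=O(1)$ with $t^n\le1/K$ and put $g(\xi')=P(\xi',\psi(\xi'))$.

On a line, a sublevel set of $P^2+\tilde P^2$ has at most $d$ components. So the set in the proposition is covered by at most $d$ convex sets $\sigma'\subset q$ on which $|P|+|\tilde P|\les K^{-1/2}$. Each $\sigma'$ lies within distance $O(K^{-1/2}t^{-1})$ of the graph of $\psi$.

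Now dilate $q$ to unit size. Then $\psi$ and $g$ have bounded coefficients. Since $\sigma'$ is convex, $\psi$ is close to an affine function on every segment in the projection of $\sigma'$. Hence this projection has $\fl\les K^{-1/2}t^{-3}\ll K^{-1/3}$. Apply Lemma \ref{lem:rect} with $K^{1/3}$ in place of $K$. For each $\omega$ take a bump adapted to the slab of thickness $O(K^{-1/3})$ around the graph over $2\omega$, equal to $1$ on the $K^{-1/3}$-neighbourhood of the graph over $\omega$. On this slab $|P|\les K^{-1/3}$. Undoing the dilation gives the required system.
\end{proof}

\subsection{Convex hulls}
We need Theorem \ref{thm:B} in the form of a covering statement. It is close to the factoring of convex sets in \cite{WZ} and \cite[Section~4]{GWZahl}.

\begin{lemma}\label{lem:hull}
Let $\mathcal P$ be a family of at most $R^{O(1)}$ boxes with sides comparable to $a\le b\le c$. It can be partitioned into subfamilies $\mathcal P_W$ whose convex hulls $W$ have diameter $O(c)$ and satisfy
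\[
\sum_W|W|\lea\Big|\bigcup\mathcal P\Big|,\qquad|W|\lea\Big|\bigcup\mathcal P_W\Big|.
\]
\end{lemma}

\begin{proof}
Sorting the boxes by their centres and rescaling, we may assume that $c=1$ and that all boxes lie in a ball of radius $O(1)$. We first show that
\begin{equation}\label{eq:WZ}
\Big|\bigcup\mathcal P\Big|\gtrapprox\Delta^{-1}\sum_{P\in\mathcal P}|P|,\qquad\Delta=\Delta(\mathcal P).
\end{equation}
As $\Delta\gtrsim\sum|P|$, this holds with loss $a^{-2}$. So we may assume $a\le R^{-\kappa}$.

In each $P$ choose $\lceil b/a\rceil$ independent random tubes of radius $\sim a$ and length $\sim1$. Their endpoints are uniformly distributed on two segments of length $\sim b$, parallel to the middle axis of $P$ and near its two ends. Keep each tube with probability $1/\Delta$.

Let $U$ be a convex set of diameter $\sim1$, and suppose that it contains a possible tube of $P$. Let $sb$ be the greatest length, capped at $b$, of a segment in $U$ parallel to the middle axis of $P$. Then $a/b\les s\le1$, and a random tube of $P$ lies in $U$ with probability $O(s^2)$. Moreover, $P$ lies in the intersection of the $O(1/s)$-fold dilate of $U$ with a ball of radius $O(1)$. This is a convex set of volume $O(s^{-2}|U|)$. So the boxes with a given dyadic value of $s$ have total volume $O(\Delta s^{-2}|U|)$. Hence the expected number of kept tubes in $U$ is $O(a^{-2}|U|\log R)$.

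It suffices to test $R^{O(1)}$ boxes $U$. By Chernoff's inequality, the family $\mathcal T$ of kept tubes satisfies $\Delta(\mathcal T)\les\log R$ with probability $1-o(1)$. Its expected cardinality is $\sim a^{-2}\Delta^{-1}\sum|P|\gtrsim1$, and a fixed proportion of this is attained with probability $\gtrsim1$. Theorem \ref{thm:B} gives \eqref{eq:WZ}.

Let $V=|\bigcup\mathcal P|$. By \eqref{eq:WZ}, among any $n$ of the boxes there are $k\ge1$ whose convex hull has volume $\lea Vk/n$. Remove them and repeat. The sum of the ratios $k/n$ is $O(\log R)$, so we obtain a partition with $\sum|W|\lea V$. Now take a partition which minimizes $\sum|W|$. Applying what we have just proved to each $\mathcal P_W$ gives the second inequality.
\end{proof}

\section{Square function estimates for plane curves}\label{sec:curves}

\subsection{The sphere}
We first pass from Theorem \ref{thm:A} to the square function estimate for spheres; compare \cite{Temur1,Temur2}. We use the following inequality of Carbery--Iliopoulou--Wang \cite[Theorem~1.2]{CIW}. For $w\geq 0$, a ball $B$ of radius $r\ge1$ and $g\in L^2(\mathbb S^2)$,
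\begin{equation}\label{eq:CIW}
\int_B|\widehat{g\,d\sigma}|^2w\les_\kappa r^\kappa\sup_T\Big(\int_Tw^2\Big)^{1/2}\|g\|_2^2,
\end{equation}
where $T$ ranges over the $r^{1/2}\times r^{1/2}\times r$ tubes.

\begin{lemma}\label{lem:sphere}
Let $R^{-O(1)}\le\ell\le r\le R^{O(1)}$. Suppose that each $\hat v_j$ is supported within distance $O(\ell^2/r)$ of a sphere of radius $r$, whose centre may depend on $j$. Then $\nn v\lea\nn{\Pi_\ell v}$.
\end{lemma}

\begin{proof}
Let $r=1$, and regard $v$ as an $\ell^2$-valued function. With $Q$ ranging over a tiling by cubes of side $1/\ell$, put
\[
\|v\|_{X_p}^p=\sum_Q|Q|\Big(\frac1{|Q|}\int_Q|v|^2\Big)^{p/2}.
\]
By \eqref{eq:lo} and \eqref{eq:lb}, $\|v\|_{X_p}\sim\|\Pi_\ell v\|_{L^p(\ell^2)}$ for $p\ge2$. The norm $X_p$ is invariant under modulations of the $v_j$. So we may assume that $\hat v$ is supported in $\{||\xi|-1|\le\delta\}$ with $\delta\sim\ell^2$, and that $\delta$ is small. For $2<p<3$ let $C_p<\infty$ be the best constant in $\|v\|_p\le C_p\|v\|_{X_p}$ for such $v$.

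Let $S$ have the multiplier $\zeta((|\xi|-1)/\delta)$, where $\zeta\in C_c^\infty(\R)$ equals $1$ on $[-1,1]$. Radial multipliers of this form are averages of dilated Riesz means of order $\kappa$, with total mass $O(\delta^{-\kappa})$. By Theorem \ref{thm:A} and the Marcinkiewicz--Zygmund theorem, they have norm $\lea1$ on $L^p(\ell^2)$ for $2\le p\le3$, and hence on $X_p$. Splitting $\zeta$ into boundedly many pieces of small support and dilating, we also get
\[
\|Sg\|_p\lea C_p\|g\|_{X_p}\quad\text{for all }g.
\]

Let $\Lambda\ge1$, and let $F$ be the set where $|v|^2$ exceeds $\Lambda$ times its average over the cube $Q$ containing the point. Then $|F\cap Q|\le|Q|/\Lambda$ for all $Q$. Apply \eqref{eq:CIW} with $w=1_F$ on balls of radius $1/\delta$, for each sphere in the support of the multiplier. Integrating in the radius and summing over the balls gives $\|1_FS\|_{X_2\to X_2}\lea\Lambda^{-1/4}$. Since $\|1_FS\|_{X_3\to X_3}\lea1$, interpolation gives $\|1_FS\|_{X_p\to X_p}\lea\Lambda^{-\theta}$ with $\theta=\theta(p)>0$. From $v=Sv=S(1_{F^c}v)+S(1_FSv)$ we obtain
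\[
C_p\lea\Lambda^{1/2}+\Lambda^{-\theta}C_p.
\]
Taking for $\Lambda$ an arbitrarily small power of $R$ gives $C_p\lea1$.

Finally, localize to cubes $B$ of side $1/\delta$. By Bernstein's and H\"older's inequalities,
\[
\|\phi_Bv\|_3\les\|\phi_Bv\|_p\lea\|\phi_Bv\|_{X_p}\les\delta^{1-3/p}\big\|(1+\delta\dist(\cdot,B))^{-10}v\big\|_{X_3}.
\]
Sum the cubes of these inequalities over $B$, and take $p$ close to $3$.
\end{proof}

\subsection{Algebraic curves in planes}
Let the box $\Theta_j$ have half-sides $1/a_j\ge1/b_j\ge1/c_j$. We call a plane \emph{admissible} for $\Theta_j$ if it is parallel to a shortest side of $\Theta_j$. If $\Theta_j$ is a cube, all planes are called admissible. If $e$ is the unit normal of an admissible plane, then $e/b_j$ has normalized length $O(1)$. This is the only property that we use.

In the rest of this section and in the next one, $R^{-O(1)}\le\delta\le R^{-\gamma}$. The following proof approximates a curve by circles one scale at a time, in the manner of Pramanik--Seeger \cite{PS}.

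\begin{lemma}\label{lem:curve}
For each $j$ let $H_j$ be an admissible plane and $\Gamma_j\subset H_j$ an algebraic curve of degree at most $d$. Suppose that $\supp\hat v_j\subset O(1)\Theta_j$ lies within Euclidean distance $O(\delta/b_j)$ of $H_j$ and within normalized distance $O(\delta)$ of $\Gamma_j$. Put $t=\delta^\e$. Then
\[
\nn v\lea\nn{\bA'v}+t^{-C}\nn{\bA''v},
\]
where $\bA'$ and $\bA''$ are systems of bounded overlap which do not depend on $v$. Their bumps are supported within normalized distance $O(t)$ and $O(\delta^{1/2})$ of lines, respectively. Each bump is the product of a function on $H_j$ and a fixed cutoff in the normal direction, which equals $1$ on $\supp\hat v_j$.
\end{lemma}

\begin{proof}
We suppress $j$. On $H$ choose orthonormal coordinates $(\rho_1y_1,\rho_2y_2)$ with $\rho_1\ge\rho_2$, such that the normalized distance is comparable to the Euclidean distance in $y$. Since $H$ contains a direction in the span of the two longest sides of $\Theta$, we have $\rho_1\gtrsim1/b$. Let $z$ be the Euclidean normal coordinate. By admissibility, every point of $\supp\hat v$ satisfies
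\[
|y|\les1,\qquad\dist(y,\Gamma)\les\delta,\qquad|z|\les\delta/b\les\delta\rho_1.
\]
All multipliers below include a cutoff to $|z|\les\delta/b$.

\emph{Covering the curve.} In the bounded region, $\Gamma$ consists of $O(1)$ points, vertical segments, and graphs $y_2=h(y_1)$ over intervals $J$ on which $h,h',h'',h'''$ are monotone and of constant sign. The number of these pieces depends only on $d$. By the mean value theorem, $|h^{(k)}|\les\dist(y_1,\partial J)^{-k}$ for $k\le3$. Let $J'\subset J$ be the interval where $\dist(y_1,\partial J)>t$ and $|h''|>t$. Then
\begin{equation}\label{eq:h}
|h'|\les t^{-1},\qquad t\le|h''|\les t^{-2},\qquad|h'''|\les t^{-3}\qquad\text{on }J'.
\end{equation}
Let $J''$ be $J'$ with a piece of length $t$ removed at each end. Over $J\setminus J''$ the graph lies within $O(t)$ of boundedly many lines.

For each of these lines, and for lines through the points and segments, take a bump equal to $1$ on a strip of width $O(t)$ around it. These bumps form $\bA'$. For each graph over $J''$ put
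\[
m=\sum_km_k,\qquad m_k(y)=\zeta(\delta^{-1/2}y_1-k)\,\zeta_0\big(t^3\delta^{-1}(y_2-h_k(y_1))\big).
\]
Here $\zeta,\zeta_0\in C_c^\infty(\R)$, the integer translates of $\zeta$ sum to $1$, and $\zeta_0=1$ near $0$. The sum runs over the $k$ with $\dist(k\delta^{1/2},J'')\le t/2$, and $h_k$ is the tangent to $h$ at $k\delta^{1/2}$. By \eqref{eq:h}, $m=1$ within $O(\delta)$ of the graph over $J''$, and $|y_2-h(y_1)|\les\delta t^{-3}$ on $\supp m$. The bumps $m_k$ form $\bA''$.

\emph{One graph.} We claim that for every family $g$, with one such multiplier $m$ attached to each member,
\begin{equation}\label{eq:graph}
\nn{m(D)g}\lea t^{-C}\nn{(m_k(D)g)_k}.
\end{equation}
By pigeonholing we may assume $\rho_1\sim\rho$ for all members. Put $\ell_i=\rho t^{5+i/2}$. The Euclidean curvature of the graph is
\[
\varkappa=\rho_2\rho_1^{-2}|h''|\big(1+\rho_2^2\rho_1^{-2}h'^2\big)^{-3/2}.
\]
By \eqref{eq:h}, $t^4\rho_2\rho^{-2}\les\varkappa\les t^{-2}\rho^{-1}$ and $|\partial_{y_1}\log\varkappa|\les t^{-4}$. So $\varkappa$ is constant up to a factor $1+O(t)$ on each cube of side $\ell_0$. Apply $\Pi_{\ell_0}$ to $m(D)g$, and sort the pieces into $O(t^{-1}\log R)$ classes, in each of which $\varkappa=(1+O(t))\varkappa_0$ with a common $\varkappa_0$. This costs $t^{-C}\log R$. Fix one class.

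An arc of the graph of length $O(\ell_i)$ lies within $O(t\varkappa_0\ell_i^2)$ of a circle of radius $1/\varkappa_0$. As long as $\ell_i\ge\rho\delta^{1/2}t^{-4}$, we also have
\[
\rho_2\delta t^{-3}+\varkappa_0(\delta\rho)^2\les t\varkappa_0\ell_i^2=\varkappa_0\ell_{i+1}^2.
\]
Hence the part of $\supp m$ in a cube of side $O(\ell_i)$ lies within $O(\varkappa_0\ell_{i+1}^2)$ of the sphere which has this circle as a great circle. By Lemma \ref{lem:sphere}, we may pass from the pieces at scale $\ell_i$ to the pieces at scale $\ell_{i+1}$ with a loss $\lea1$. After $O(1/\e)$ steps we reach cubes of side at most $\rho\delta^{1/2}t^{-4}$. Each of them meets the supports of $O(t^{-4})$ of the $m_k$. The Cauchy--Schwarz inequality and Lemma \ref{lem:orth}(i) give \eqref{eq:graph}.

\emph{Conclusion.} List the multipliers as $m^1,m^2,\dots$, first those of the strips and then those of the graphs. Then
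\[
v=\sum_i\prod_{l<i}(1-m^l(D))\,m^i(D)v.
\]
By Lemma \ref{lem:orth}(i) and \eqref{eq:graph}, $m^l(D)$ acts on families with norm $\lea1$ for a strip and $\lea t^{-C}$ for a graph. So the terms of the strips are $\lea\nn{\bA'v}$, and those of the graphs are $\lea t^{-C}\nn{\bA''v}$.
\end{proof}

We recall the sublevel set estimate for polynomials \cite{CW}. If $P$ has degree at most $d$ and $\sup|P|\ge\delta^{1/2}$ on a ball of radius $\sim1$ in $\R^n$, then the part of $\{|P|\le A\delta\}$ in the doubled ball has measure $O(\delta^{1/(2d)})$. It therefore contains no ball of radius $\gg\delta^{1/(2nd)}$. Consequently, in the original ball,
\begin{equation}\label{eq:sub}
\{|P|\le A\delta\}\text{ lies within }O(\delta^{1/(2nd)})\text{ of the hypersurface }\{P^2=A^2\delta^2\}.
\end{equation}

\begin{corollary}\label{cor:slab}
There is $\eta_1=\eta_1(d,\e)\in(0,1)$ with the following property. Let $v$ satisfy $(H_\delta)$, and let $\supp\hat v_j$ lie within Euclidean distance $O(\delta/b_j)$ of an admissible plane $H_j$. Then $\nn v\lea K^\e\nn{\bA v}$ for some $K\in[\delta^{-\eta_1},\delta^{-1}]$ and some $K$-thin decomposition $\bA$.
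\end{corollary}

\begin{proof}
The orthogonal projection onto $H_j$ moves points of $\supp\hat v_j$ by normalized distance $O(\delta)$. So the projected support lies in a disc in $H_j$ of normalized radius $\sim1$, and $|P_j|\les\delta$ on the projected support. If $|P_j|\le\delta^{1/2}$ on the whole disc, then $\supp\hat v_j$ is already $\delta^{-1/2}$-thin. For the other $j$ use \eqref{eq:sub} with $n=2$, and apply Lemma \ref{lem:curve} with $\delta^{1/(4d)}$ in place of $\delta$ and $\e/(2C)$ in place of $\e$. Of the three resulting terms keep the largest.
\end{proof}

\section{Estimates for boxes of one shape}\label{sec:one}

In this section we prove Proposition \ref{prop:main} for translates of one box. It matters for Section \ref{sec:all} that the exponent $\eta_2$ below is independent of $\gamma$ and $N$.

\begin{proposition}\label{prop:one}
There is $\eta_2=\eta_2(d,\e)\in(0,1)$ with the following property. Let $u$ satisfy $(H_\delta)$, where all $\Theta_j$ are translates of one box. Then $\nn u\lea K^\e\nn{\bA u}$ for some $K\in[\delta^{-\eta_2},\delta^{-1}]$ and some $K$-thin decomposition $\bA$.
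\end{proposition}

\begin{proof}
It suffices to obtain the loss $K^{C\e}$. After a linear change of variables and modulations, $\Theta_j=[-1,1]^3$. The members with $|P_j|\le\delta^{1/2}$ on $\Theta_j$ are already $\delta^{-1/2}$-thin, so we assume that there are none. Put $L=\delta^{-1/(6d)}$. By \eqref{eq:sub}, $\supp\hat u_j$ lies within $O(1/L)$ of a bounded part $Z_j$ of an algebraic hypersurface of degree at most $2d$. By the Yomdin--Gromov lemma \cite{Burguet}, $Z_j$ is the union of the images of $O(1)$ semialgebraic maps $\Phi:(0,1)^2\to\R^3$, with complexity bounded in terms of $d$ and $\|\Phi\|_{C^2}\les1$.

Define $\nu$ by $L=\nu^{-4(3/2)^n}$, where $n=n(d,\e)$ is a large integer. Cut $(0,1)^2$ into squares of side $\sim\nu^4$, and call their images \emph{patches}. Assign each $\pi\in\Pi_{1/L}$ meeting $\supp\hat u_j$ to a patch within distance $O(1/L)$. This gives $u_j=\sum_pu_{j,p}$ with $O(\nu^{-8})$ terms.

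Call a patch \emph{regular} if $|\partial_1\Phi\times\partial_2\Phi|\ge\nu$ at its centre. On a regular patch the unit normal varies by $O(\nu^3)$, and $|\Phi(s)-\Phi(s')|\gtrsim\nu|s-s'|$. Sort the regular patches of all $j$ into $O(\nu^{-6})$ classes $\alpha$, so that the normals in a class are within $O(\nu^3)$ of a unit vector $n_\alpha$. Put
\[
u^\alpha=(u_{j,p})_{(j,p)\in\alpha},\qquad E_\alpha=\sum_{(j,p)\in\alpha}|u_{j,p}|^2.
\]
Localize to cubes $Q$ of side $1/\nu$. Call $\alpha$ \emph{significant} for $Q$ if $\nn{\phi_Qu^\alpha}\ge\nu^{12}\nn{\phi_Qu}$. Call $Q$ \emph{broad} if three significant classes satisfy $|\det(n_{\alpha_1},n_{\alpha_2},n_{\alpha_3})|\ge\nu$, and \emph{narrow} otherwise.

\medskip

\emph{Broad cubes.} We use the induction on scales of Bennett--Carbery--Tao \cite{BCT}, which allows the surface to depend on $j$. For a triple with determinant at least $\nu$ put
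\[
I(r)=\int\prod_{i=1}^3(E_{\alpha_i}*\varphi_r)^{1/2}.
\]
By Bernstein's inequality, $\nn{\phi_Qu^\alpha}^2\les\int|\phi_Q|^2E_\alpha\les\nu^{-C}E_\alpha*\varphi_{\nu^{-4}}$ on $Q$. Hence
\begin{equation}\label{eq:broad}
\sum_{Q\text{ broad}}\nn{\phi_Qu}^3\les\nu^{-C}\max I(\nu^{-4}),
\end{equation}
where the maximum is taken over the triples.

Let $\nu^{-4}\le r\le L^{2/3}$ and $r'=r^{3/2}$. In a cube of side $O(1/r)$, a regular patch lies within $O(\nu^{-2}r^{-2})=O(1/r')$ of a tangent plane. So each member $g$ of $\Pi_{1/r}u^\alpha$ has Fourier support in a translate of $O(1)T_g^*$, where $T_g$ is an $r\times r\times r'$ tube with direction $n_\alpha+O(\nu^3)$. Let $\tilde\varphi_{T_g}$ be the weight with exponent $20$. By \eqref{eq:lo} and \eqref{eq:lc},
\[
E_\alpha*\varphi_r\les\sum_g\mu_g*\frac{1_{T_g}}{|T_g|},\qquad\mu_g=|g|^2*\varphi_r*\tilde\varphi_{T_g}.
\]
By \eqref{eq:lb}, the average of $\sum_g\mu_g$ over a ball of radius $\sim r'$ is $\les E_\alpha*\varphi_{r'}$ at each point of the ball.

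Guth's multilinear Kakeya inequality \cite{Guth} states that three families $\mathcal T_i$ of tubes of radius $r$, whose directions have determinants $\gtrsim\nu$, satisfy
\[
\int\prod_{i=1}^3\Big(\sum_{T\in\mathcal T_i}c_T1_T\Big)^{1/2}\les\nu^{-1/2}r^3\prod_{i=1}^3\Big(\sum_{T\in\mathcal T_i}c_T\Big)^{1/2},\qquad c_T\ge0.
\]
Applied on each ball of radius $r'$, it gives $I(r)\les\nu^{-1/2}I(r')$. We iterate this $n$ times and use \eqref{eq:lo} once more:
\[
I(\nu^{-4})\les\nu^{-n/2}I(L)\les\nu^{-n/2}\nn{\Pi_{1/L}u}^3.
\]
The system $\Pi_{1/L}$ is $L$-thin, and $\nu^{-C-n/2}\le L^\e$ if $n$ is large. By \eqref{eq:broad}, the broad cubes give an acceptable contribution.

\medskip

\emph{Narrow cubes.} Fix a narrow $Q$. There is a unit vector $e$ with $|e\cdot n_\alpha|\les\nu^{1/2}$ for all significant $\alpha$. Indeed, either all these $n_\alpha$ are within $O(\nu^{1/2})$ of one line, or two of them have a cross product of length at least $\nu^{1/2}$, and we take $e$ parallel to it.

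Write $\phi_Qu=v+v'$, where $v'$ collects the regular patches in classes that are not significant. Then
\begin{equation}\label{eq:small}
\nn{v'}\les\nu^{-4}\nu^{-6}\nu^{12}\nn{\phi_Qu}=\nu^2\nn{\phi_Qu}.
\end{equation}
The family $v$ satisfies $(H_\nu)$, and $\supp\hat v_j$ lies within $O(\nu)$ of the sets
\[
\Phi\big(\{|e\cdot(\partial_1\Phi\times\partial_2\Phi)|\les\nu^{1/2}\}\big).
\]
By the area formula, the projection of such a set onto $e^\perp$ has area $O(\nu^{1/2})$. It is semialgebraic of bounded complexity. So it lies within $O(\nu^{1/4})$ of its boundary, which is contained in an algebraic curve of degree $O_d(1)$.

For each $s\in\R$, restrict $v_j$ to the plane $x\cdot e=s$. Extend it to $\R^3$ by multiplying with a fixed function of $x\cdot e$ whose Fourier support lies in $[-\nu^{1/4},\nu^{1/4}]$. Lemma \ref{lem:curve} applies to these functions with $\nu^{1/4}$ in place of $\delta$, and with $\e\eta_1/(2C)$ in place of $\e$. Its multipliers do not depend on $s$, so we may integrate the cube of the resulting inequality in $s$. We obtain
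\[
\nn v\lea K_1^{\e\eta_1}\nn{\bA_1v},
\]
where $K_1\le1/\nu$ is one of two positive powers of $1/\nu$, and each member of $\bA_1v$ has Fourier support within $O(1/K_1)$ of a plane parallel to $e$.

Apply Corollary \ref{cor:slab} to $\bA_1v$ with $1/K_1$ in place of $\delta$. This gives $K\in[K_1^{\eta_1},K_1]$ and a $K$-thin decomposition $\bA_Q$ with $\nn v\lea K^{2\e}\nn{\bA_Qv}$. By \eqref{eq:bdd},
\[
\nn{\phi_Qu}\lea K^{2\e}\big(\nn{\bA_Q\phi_Qu}+\nn{v'}\big).
\]
The last term is absorbed by \eqref{eq:small}, since $K\le1/\nu$ and $\nu$ is at most a fixed negative power of $R$. Sort the cubes by the dyadic size of $K$, and sum over $Q$ by \eqref{eq:super}. As $\nu\le1/K$, the decomposition $u\mapsto(\bA_Q\phi_Qu)_Q$ is $K$-thin.
\end{proof}

\section{Estimates for boxes of arbitrary shapes}\label{sec:all}

We now prove Proposition \ref{prop:main}. Again it suffices to obtain the loss $K^{C\e}$. Let $\Theta_j^*$ be the box centred at the origin which is dual to $\Theta_j$. By pigeonholing we may assume that its half-sides lie in $[a,2a]$, $[b,2b]$ and $[c,2c]$, with $a\le b\le c$ independent of $j$. Tile $\R^3$ by translates of $\Theta_j^*$. We call them \emph{tiles of type $j$}, and write $j(\tau)$ for the type of a tile $\tau$.

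\subsection{Reduction to sets of tiles}
Let $\mathcal T$ be a set of at most $R^{O(1)}$ tiles, and let $V$ be the volume of their union. We shall find $K\in[R^\eta,\delta^{-1}]$ and a $K$-thin decomposition $\bA$ such that
\begin{equation}\label{eq:tiles}
\mathcal E(\mathcal T):=\sum_{\tau\in\mathcal T}\int_\tau|u_{j(\tau)}|^2\lea V^{1/3}K^{C\e}\nn{\bA u}^2.
\end{equation}

Let us see why this suffices. Let $B$ be a cube of side $R^{N}/\delta$, and let $w\ge0$ be supported in $B$ with $\|w\|_3=1$. Put $w_j=w*\varphi_{\Theta_j^*}$. By \eqref{eq:lc}, $\sum_j\int|u_j|^2w\les\sum_j\int|u_j|^2w_j$. The function $w_j$ is constant up to a bounded factor on each tile of type $j$, and
\[
w_j\le R^{O(1)}(1+R^{-N}\delta\dist(\cdot,B))^{-10}.
\]
If $A$ is large, H\"older's inequality shows that the tiles with $w_j\le R^{-A}$ contribute at most $R^{-2}\nn u^2$. The other tiles form $O(\log R)$ sets $\mathcal T$ of cardinality $R^{O(1)}$, on each of which $w_j\sim s$ for some $s$. Such a set lies in $\{\cM w\gtrsim s\}$, so $sV^{1/3}\lea1$ by Lemma \ref{lem:max}. Thus \eqref{eq:tiles} and duality bound the square function of $u$ on $B$.

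We apply this to $\phi_Bu$, which also satisfies $(H_\delta)$, and get
\[
\Big\|\Big(\sum_j|u_j|^2\Big)^{1/2}\Big\|_{L^3(B)}\lea K_B^{C\e}\nn{\bA_B\phi_Bu}+R^{-1}\nn{\phi_Bu}.
\]
Sum the cubes of these inequalities over a tiling, absorb the last term, sort the $B$ by the dyadic size of $K_B$, and use \eqref{eq:super}. This proves Proposition \ref{prop:main}.

To prove \eqref{eq:tiles} we may split $\mathcal T$ into boundedly many classes, and use a different $K$ for each class.

\subsection{Thickening the tiles}
Let $\eta_1$ and $\eta_2$ be the exponents from Corollary \ref{cor:slab} and Proposition \ref{prop:one}. Put $M=\delta^{-\e\eta_2}$, and let $I\ge1$ be the least integer with $M^Ia\ge Mb$. Note that $I=O(1)$. Define downwards
\[
\lambda_I=M^{-\e},\qquad K_i=\lambda_{i+1}^{-1/10},\qquad\lambda_i=K_i^{-\e\eta_1}\qquad(0\le i<I).
\]
All $K_i$ lie between $M$ and a positive power of $R$ which depends only on $d,\e,\gamma,N$. Let
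\[
Y_0=\bigcup_{\tau\in\mathcal T}\tau,\qquad Y_{i+1}=\{\cM1_{Y_i}>\lambda_{i+1}\}.
\]
By Lemma \ref{lem:max},
\begin{equation}\label{eq:Yi}
|Y_i|\lea(\lambda_1\cdots\lambda_i)^{-3}V\le\lambda_i^{-4}V.
\end{equation}

Let $\tau^{(i)}$ be the box obtained from $\tau$ by increasing every half-side shorter than $M^ia$ to $M^ia$. Thus $\tau^{(0)}=\tau\subset Y_0$. Let $\mathcal T_i$ be the set of tiles for which $i$ is the largest index in $\{0,\dots,I\}$ with $\tau^{(i)}\subset Y_i$. For a fixed $i$, let $B_j$ be the box centred at the origin of which the $\tau^{(i)}$ of type $j$ are translates.

For $i=I$, Lemma \ref{lem:orth}(ii) and \eqref{eq:Yi} give
\[
\mathcal E(\mathcal T_I)\lea M^{2\e}V^{1/3}\nn{(\Pi_{B_j^*}u_j)_j}^2.
\]
Two of the normalized sides of $B_j^*$ are $O(1/M)$. So this system is $M$-thin, and \eqref{eq:tiles} holds for $\mathcal T_I$.

From now on fix $i<I$. Write $K=K_i$ and $\tau'=\tau^{(i)}$. The half-sides of $\tau'$ are comparable to numbers $a'\le b'\le c'$, with $a'=M^ia$.

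\subsection{Two coverings by convex sets}
For each $j$ tile $\R^3$ by translates of $KB_j$, which we call \emph{cells}. Assign each $\tau\in\mathcal T_i$ to the cell $Q$ of its type which contains its centre. Then $\tau'\subset2Q$.

Apply Lemma \ref{lem:hull} to the boxes $2Q$ of the cells that occur. This assigns to each such cell a convex hull $W\supset2Q$. For any set of these cells, the maximal function of the indicator of the union of their boxes $\tau'$ is $\gtrsim K^{-3}$ on each $2Q$. So Lemma \ref{lem:max} gives $|\bigcup2Q|\lea K^9|\bigcup\tau'|$. Since $\tau'\subset Y_i$, we obtain
\begin{equation}\label{eq:W}
\sum_W|W|\lea K^9|Y_i|\lea M^{10}V,\qquad|W\cap Y_i|\gtrapprox K^{-9}|W|.
\end{equation}

As $\lambda_{i+1}=K^{-10}$, every bounded dilate of $W$ lies in $Y_{i+1}$ when $R$ is large. If the minimal width of $W$ were at least $Ma'$, then $W$ would contain a ball of radius $\sim Ma'$, as well as some $\tau'$. A bounded dilate of $W$ would then contain $\tau^{(i+1)}$, contrary to the maximality of $i$. Hence
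\begin{equation}\label{eq:slab}
W\text{ lies in a slab of thickness }Ma'.
\end{equation}
We fix a unit normal $n_W$ of this slab.

Next apply Lemma \ref{lem:hull}, separately for each $W$, to the boxes $\tau'$ whose cells are assigned to $W$. This assigns to each $\tau$ a convex hull $W'$ of diameter $O(c')$ with $\tau'\subset W'\subset W$, and
\begin{equation}\label{eq:Wprime}
\sum_{W'}|W'|\lea\sum_W|W|\lea M^{10}V,\qquad|W'\cap Y_i|\gtrapprox|W'|.
\end{equation}
So every bounded dilate of $W'$ lies in
\[
Y^*=\{\cM1_{Y_i}>\lambda_i\},\qquad|Y^*|\lea\lambda_i^{-7}V.
\]
The first covering provides a direction which is constant on each cell. The second provides convex sets in which the density of $Y_i$ has no loss of a power of $K$.

Call $\tau$ \emph{wide} if its hull $W'$ contains a point at distance at least $M^2b'$ from the line through the long axis of $\tau$. Otherwise call $\tau$ \emph{isolated}.

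\subsection{Wide tiles}
Let $\tau$ be wide, of type $j$, with cell $Q$ and hulls $W'\subset W$. Then $c'\gtrsim M^2b'$. Let $e_3$ be the direction of the long axis of $\tau$, and let $n=n_W$. By \eqref{eq:slab}, $|e_3\cdot n|\les Ma'/c'\les1/M$. Let $e$ be a unit vector orthogonal to $e_3$ and $n$. It depends only on $j$ and $Q$.

The symmetric convex set $W'-W'$ contains $B_j$ and a vector
\[
v=s_1e_3+s_2e+s_3n
\]
at distance at least $M^2b'$ from $\R e_3$. We have $|s_1|\les c'$. By \eqref{eq:slab}, $|s_3|\le|v\cdot n|+|s_1||e_3\cdot n|\les Ma'$. Therefore $|s_2|\gtrsim M^2b'$, and
\[
Mb'e=\frac{Mb'}{s_2}(v-s_1e_3)+O(a')\,n\in O(1)(W'-W').
\]
Since $Kb\le Mb'$, it follows that
\[
\tau+[-Kb,Kb]\,e\subset Y^*.
\]

Put $B_{j,Q}=\Theta_j^*+[-Kb,Kb]e$. We have $|\phi_Q|\ge1$ on $\tau$. So Lemma \ref{lem:orth}(ii), applied to the family $(\phi_Qu_j)_{j,Q}$, gives
\[
\mathcal E(\mathcal T_i^{\rm wide})\lea\lambda_i^{-7/3}V^{1/3}\nn g^2,\qquad g=(\Pi_{B_{j,Q}^*}\phi_Qu_j)_{j,Q}.
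\]
The Fourier support of $\phi_Q$ has normalized diameter $O(1/K)$, and $\delta\le1/K$. Hence $g$ satisfies $(H_{1/K})$. Each member of $g$ has Fourier support within Euclidean distance $O(1/(Kb))$ of a plane with normal $e$. This plane is admissible, because $e\perp e_3$.

Corollary \ref{cor:slab} gives $K'\in[K^{\eta_1},K]$ and a $K'$-thin decomposition $\bA$ with $\nn g\lea K'^{\e}\nn{\bA g}$. The decomposition $u\mapsto\bA g$ is $K'$-thin as well, and $\lambda_i^{-1}=K^{\e\eta_1}\le K'^{\e}$. This proves \eqref{eq:tiles} for the wide tiles.

\subsection{Isolated tiles}
Let $\tau$ be isolated and of type $j$. By \eqref{eq:slab}, its hull satisfies $|W'|\les Ma'\cdot M^2b'\cdot c'\sim M^3|B_j|$. Since $W'$ contains a translate of $B_j$, this implies
\begin{equation}\label{eq:shape}
B_j\subset W'-W'\subset O(M^3)B_j.
\end{equation}

Call two symmetric boxes similar if each lies in the double of the other. Among the $B_j$ choose a maximal set of \emph{shapes} $S$ of which no two are similar. Assign each $j$ to one shape $S(j)$ similar to $B_j$. Let $Z_S$ be the union of the boxes $\tau'$ of the isolated tiles with $S(j(\tau))=S$.

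After a linear map which makes $W'-W'$ comparable to the unit ball, a box satisfying \eqref{eq:shape} is determined up to similarity by its edge vectors, rounded at a scale $\sim M^{-3}$. So the isolated tiles with a given hull $W'$ have $O(M^C)$ different shapes. By \eqref{eq:Wprime},
\[
\sum_S|Z_S|\les M^C\sum_{W'}|W'|\lea M^CV.
\]

Let $g_S=(\Pi_{S^*}u_j)_{S(j)=S}$. We have $1_{Z_S}\les1_{Z_S}*\varphi_S$. So \eqref{eq:lo} and H\"older's inequality give
\[
\mathcal E(\mathcal T_i^{\rm iso})\les\sum_S|Z_S|^{1/3}\nn{g_S}^2\lea M^CV^{1/3}\Big(\sum_S\nn{g_S}^3\Big)^{2/3}.
\]
The body $S^*$ has normalized diameter $O(1)$ with respect to each $\Theta_j$ with $S(j)=S$. Hence the non-zero members of $g_S$ satisfy $(H_\delta)$ with translates of $S^*$ as boxes. Moreover, a set which is thin with respect to such a translate is also thin with respect to $\Theta_j$.

Proposition \ref{prop:one} gives $K_S\in[\delta^{-\eta_2},\delta^{-1}]$ and a $K_S$-thin decomposition $\bA_S$ with $\nn{g_S}\lea K_S^\e\nn{\bA_Sg_S}$. We sort the shapes by the dyadic size of $K_S$ and sum by \eqref{eq:super}. Each $j$ belongs to only one shape, so $u\mapsto(\bA_Sg_S)_S$ is a decomposition. Finally, $M=\delta^{-\e\eta_2}\le K_S^\e$. This proves \eqref{eq:tiles} for the isolated tiles, and the proof of Proposition \ref{prop:main} is complete. \qed

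\end{document}
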